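\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{main}{Theorem}
\newtheorem{maincoro}{Corollary}
\newtheorem*{question}{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\E}{\mathsf{E}}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\ord}{ord}

\title[Zeros of $p$-adic forms]{$p$-adic Forms Have Zeros in Quasi-Exponentially Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every prime $p$, any $r$ forms of degree at most $d$ over $\QQ_p$ have a nontrivial common zero once the number of variables exceeds $(2r)^{d^{O(\log d)}}$. Previous bounds in this problem of Artin were at least doubly exponential in $d$, while $\exp(d^{1-o(1)})$ variables are known to be necessary for infinitely many $d$. The proof replaces diagonalization by a structure-vs-randomness argument. We minimize a cost over weighted integral models of the system, and use inequalities between partition rank and analytic rank to show that a minimal model has a smooth point. As corollaries we obtain a bound of the same shape for rational zeros of nonsingular indefinite forms, and an analogue of Warning's second theorem for every modulus.
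\end{abstract}

\maketitle

\section{Introduction}

One of the oldest uses of the dichotomy between structure and randomness is to solve polynomial equations. A form of high rank is equidistributed, so it has zeros. A form of low rank vanishes wherever a few forms of smaller degree do. This is the basis of Schmidt's work on Diophantine equations~\cite{Schmidt85}. For tensors over finite fields the dichotomy is now sharp: partition rank is bounded linearly by analytic rank. Cohen and Moshkovitz~\cite{CM} proved this over large fields, Moshkovitz and Zhu~\cite{MZ} proved it over all finite fields up to a logarithmic factor, and Chen and Ye~\cite{CY} removed that factor. Here we bring the dichotomy to bear on equations over the $p$-adic numbers, where a form can be structured modulo one power of $p$ and random modulo another.

To state the problem, call a system of forms over $\QQ_p$ \emph{anisotropic} if its only common zero is $0$. Let $v(d,r)$ be the largest number of variables in an anisotropic system of $r$ forms of positive degrees at most $d$, over all primes $p$.

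Artin conjectured that $v(d,1)=d^2$. Ax and Kochen~\cite{AK} confirmed his prediction for all primes that are large in terms of $d$, but Terjanian~\cite{Terjanian} refuted it in general. It is in fact very far from true. Arkhipov and Karatsuba~\cite{ArKa}, Lewis and Montgomery~\cite{LM}, and Brownawell~\cite{Brownawell} showed that
\begin{equation}\label{eq:lower}
v(d,1)\ge\exp\big(d^{1-o(1)}\big)\qquad\text{for infinitely many } d.
\end{equation}
That $v(d,r)$ is finite is a theorem of Brauer~\cite{Brauer} from 1945. His method was made more efficient by Leep and Schmidt~\cite{LS}, by Schmidt~\cite{Schmidt84}, and in 1998 by Wooley~\cite{Wooley}, who proved
\begin{equation}\label{eq:wooley}
v(d,r)\le (rd^2)^{2^{d-1}}.
\end{equation}
To our knowledge, later improvements concern small degrees (e.g.,~\cite{HB1}) and leave the doubly exponential growth in place. A full exponential thus separates~\eqref{eq:lower} from~\eqref{eq:wooley}.

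\begin{question}
Does $v(d,1)$ grow exponentially or doubly exponentially with $d$?
\end{question}

We show that the truth lies near the exponential end.

\begin{main}\label{theo:main}
There is an absolute constant $C$ such that for all $d\ge2$ and $r\ge1$,
\[
v(d,r)\le (2r)^{d^{C\log d}}.
\]
\end{main}

So $\log\log v(d,1)$, previously known only to be $O(d)$, is $O(\log^2d)$, and by~\eqref{eq:lower} it is at least $(1-o(1))\log d$ infinitely often. We do not obtain a bound of the form $\exp(d^{O(1)})$. The exponent of $r$ also drops, from $2^{d-1}$ to $d^{O(\log d)}$. By restriction of scalars, the theorem holds over a finite extension $L$ of $\QQ_p$ with $r[L:\QQ_p]$ in place of $r$.

Birch~\cite{Birch} proved the Hasse principle for nonsingular forms in more than $(d-1)2^d$ variables. The bottleneck in turning this into an unconditional statement is local solubility, so we obtain the following.

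\begin{maincoro}\label{coro:rational}
There is an absolute constant $C$ such that every nonsingular form of degree $d\ge2$ over $\QQ$ in more than $2^{d^{C\log d}}$ variables has a nontrivial rational zero, provided it has a nontrivial real zero. The proviso is automatic for odd $d$.
\end{maincoro}

\subsection{Warning's theorem for every modulus}

Warning's second theorem says that if $r$ polynomials of degree at most $d$ have a common zero modulo a prime $p$, then their common zeros have density at least $p^{-rd}$. Theorem~\ref{theo:main} extends this to all moduli, with an exponent that depends neither on the modulus nor on the number of variables.

\begin{maincoro}\label{coro:warning}
There is an absolute constant $C$ such that the following holds. Let $f_1,\dots,f_r\in\ZZ[x_1,\dots,x_n]$ have degree at most $d$, where $d\ge2$. If they have a common zero modulo $m$, then their common zeros have density at least
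\[
m^{-(2r)^{d^{C\log d}}}\quad\text{in }(\ZZ/m\ZZ)^n.
\]
\end{maincoro}

\subsection{Proof overview}

Let $f$ be a system of $r$ forms in $n$ variables. If $f$ is anisotropic, then the congruence $f\equiv0 \pmod{p^k}$ has density $O(p^{-nk/d})$ as $k\to\infty$. We prove a lower bound $\Omega(p^{-\mu k})$ with $\mu$ independent of $n$, which gives $n\le d\mu$.

We encode the congruence by the equations $f_i(x)=p^ky_i$, where $y_i$ is a new variable of the same degree as $f_i$. This is our first \emph{model}. Suppose that one of its equations has low rank modulo $p$, say it is congruent to $\sum g_ih_i$ with each $g_i$ of at most half its degree. We can then adjoin equations $g_i=py_i'$ and divide the old equation by $p$. This trades one congruence of high degree for several of low degree. We charge each congruence a price that increases rapidly with its degree, and we choose a model of least total cost.

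Minimality has two consequences. First, no trade as above is available, so each equation has high rank relative to the equations of lower degree. Second, the number of equations is bounded independently of $k$. Otherwise we could relax all congruences of one degree by a factor $p$, and save more than it costs to repair the congruences of higher degree. This second point lets us pass through arbitrarily many $p$-adic scales with no loss.

It remains to show that such a system has a smooth zero. We group the equations into $O(\log d)$ dyadic layers by degree and treat the layers from the bottom up. The rank of a layer may be much smaller than the number of equations below it, so all estimates have to be relative to the lower layers. For small $p$ we work on a $p$-adic ball in the manifold that they cut out. For large $p$ we count their points over finite graded $\FF_p$-algebras. In both cases, a failure produces a biased tensor, and hence a trade. Each layer raises the parameters to a power $d^{O(1)}$, which accounts for the exponent $d^{O(\log d)}$.

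\subsection*{Comparison with earlier work}
The proofs in~\cite{Brauer,LS,Schmidt84,Wooley} restrict a form to a subspace on which it is diagonal. In Wooley's version the degree falls by one at each step, and the number of equations is roughly squared. We do not diagonalize, and our degrees fall by half.

Several of our ingredients have precedents. Minimizing $p$-adic systems under linear changes of variables is classical (see~\cite{BLM,HB2}). Our models also allow nonlinear changes, akin to N\'eron blow-ups. Measuring the rank of each layer modulo the lower layers is the idea of relative rank, due to Lampert and Ziegler~\cite{LZ}. Extracting a decomposition from derivatives at a smooth point goes back to~\cite{Schmidt85}, and is developed in~\cite{CM,KLP}. Extracting one from a polynomial relation with a nonvanishing derivative is the method of~\cite{Draisma,BDE,BDLZ}. The rank inequalities in~\cite{CM,MZ,CY} concern fields. We need an inequality modulo $p^k$, with explicit dependence on the order, and we prove a polynomial one that suffices.

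\subsection{Paper organization}
Section~\ref{sec:tensors} decomposes biased tensors modulo prime powers. Section~\ref{sec:collapse} states the theorem on smooth zeros, which is proved in Section~\ref{sec:small} for small primes and in Section~\ref{sec:large} for large primes. Section~\ref{sec:models} studies minimal models. Section~\ref{sec:final} deduces Theorem~\ref{theo:main} and its corollaries.

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$. The $p$-adic valuation is denoted by $\ord$. For a polynomial, $\ord$ is the least valuation of a coefficient. A vector over $\ZZ_p$ is \emph{primitive} if it is nonzero modulo $p$. Densities and probabilities on $\ZZ_p^n$ refer to Haar measure. Implied constants are absolute unless stated otherwise. We fix $d\ge2$ and put
\[
J=\lfloor\log_2d\rfloor,\qquad \kappa_j=(8d)^{2j},\qquad K=4\kappa_{J+1}=d^{O(\log d)}.
\]

\section{Biased Tensors}\label{sec:tensors}

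For a $b$-linear form $T$ over $\ZZ_p$, let
\[
\bias_k(T)=\Ex_{s_1,\dots,s_b}\exp\big(2\pi i\,T(s_1,\dots,s_b)/p^k\big)
=\Pr\big[T(s_1,\dots,s_{b-1},\cdot)\equiv0 \bmod p^k\big].
\]
Thus $-\log_p\bias_1(T)$ is the analytic rank of $T$ modulo $p$. The second expression holds with any argument in the role of the last one. It follows that precomposing the arguments with linear maps does not decrease the bias.

We first show that all biased tensors of a suitable format satisfy one equation of low degree, to high precision.

\begin{lemma}\label{lemma:equation}
Let $b\ge2$ and $c\ge0$ be integers, and put $D=100b^2(b+c)$ and $N=D^b$. There is a polynomial $Q$ on $(\ZZ^D)^{\otimes b}$, of degree at most $4N$ and with coprime integer coefficients, such that for all $p,k$ and $T\in(\ZZ_p^D)^{\otimes b}$,
\[
\bias_k(T)\ge p^{-c}\quad\Longrightarrow\quad Q(T)\equiv0\pmod{p^{kN}}.
\]
\end{lemma}

\begin{proof}
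We claim that there is an integer polynomial map $\Theta$, of degree at most $b$ in $\nu=b(b+c)D^{b-1}$ variables, whose image modulo $p^k$ contains every $T$ with $\bias_k(T)\ge p^{-c}$. We use induction on $b$, keeping $D$ and $b+c$ fixed.

If $b=2$, the row space of $T$ over $\ZZ/p^k\ZZ$ has size $1/\bias_k(T)\le p^c$. So $T\equiv\sum_{i\le c}u_i\otimes u_i'$, which uses $2cD$ parameters.

Let $b\ge3$. Call $s$ good if $\bias_k(T(s,\cdot))\ge p^{-c-1}$. The average of these biases is $\bias_k(T)$, so the good vectors have density at least $p^{-c-1}$. Their reductions modulo $p$ therefore span a subspace of codimension at most $c+1$. Choose a basis $s_1,\dots,s_D$ of $\ZZ_p^D$ whose first $D-c-1$ members are good, and write $T=\sum_i s_i^*\otimes T(s_i,\cdot)$. We parametrize the good slices by induction, and treat the dual basis and the other slices as free parameters. The number of parameters is at most
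\[
D\cdot(b-1)(b+c)D^{b-2}+D^2+(c+1)D^{b-1}\le\nu,
\]
which proves the claim.

Now we look for $Q\ne0$ of degree at most $4N$ all of whose Hasse derivatives of order less than $N$ vanish identically on $\Theta$. There are $\binom{5N}{N}\ge5^N$ unknown coefficients. As $\nu=N/(100b)$, the number of linear conditions is at most
\[
4^N\binom{4bN+\nu}{\nu}\le 4^N(1300b^2)^{N/(100b)}<5^N.
\]
So $Q$ exists, and we scale it to have coprime integer coefficients. Taylor expansion at a point of the image of $\Theta$ that is congruent to $T$ modulo $p^k$ finishes the proof.
\end{proof}

Differentiating this equation gives a decomposition. We allow large denominators in it, since they will be cheap.

\begin{proposition}\label{prop:inverse}
Let $b,c,D,N$ be as in Lemma~\ref{lemma:equation}, and let $k\ge4\ell+4b+5$ with $\ell\ge0$. If $T$ is a $b$-linear form on $\ZZ_p^n$ with $\bias_k(T)\ge p^{-c}$, then
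\[
T(u,\dots,u)=p^{-kN}\sum_{i\le(5bN)^b}g_i(u)h_i(u)+p^\ell F(u),
\]
where $g_i,h_i,F\in\ZZ_p[u]$ are homogeneous and $g_i,h_i$ have positive degrees.
\end{proposition}

\begin{proof}
Let $X=(x_{g,i})_{g\in[b],\,i\in[D]}$ be a tuple of vectors of indeterminates. Let $T_X$ be the tensor whose entry at $I=(i_1,\dots,i_b)$ is $T(x_{1,i_1},\dots,x_{b,i_b})$. For every value of $X$ over $\ZZ_p$ we have $\bias_k(T_X)\ge p^{-c}$, and so $Q(T_X)\equiv0\pmod{p^{kN}}$. The polynomial $Q(T_X)$ has degree at most $4bN$. Expanding it in products of binomial coefficients gives
\[
\ord Q(T_X)\ge kN-\ord\big((4bN)!\big)\ge(4\ell+5)N.
\]

Choose a monomial of $Q$ whose coefficient is a unit, and let $m\le4N$ be its degree. Differentiating with respect to its variables one at a time gives polynomials $Q=Q_0,Q_1,\dots,Q_m$. Put $o_j=\ord Q_j(T_X)$. The constant term of $Q_m$ shows that $o_m\le4N$. Let $j$ be the largest index with $o_j>4N+\ell(m-j)$. The index $0$ has this property and $m$ does not. Hence $o_j>o_{j+1}+\ell$ and $o_{j+1}\le kN$.

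Say $Q_{j+1}=\partial_IQ_j$. In $Q_j(T_X)$, replace $x_{g,i_g}$ by $x_{g,i_g}+u$ for each $g\in[b]$, and take the part of degree $b$ in $u$. Only the entry $I$ of the tensor reaches degree $b$ in $u$. We obtain
\[
Q_{j+1}(T_X)\,T(u,\dots,u)+S(X,u)\equiv0\pmod{p^{o_j}}.
\]
Here each term of $S$ is a multiple of a partial evaluation of $T$ with $u$ in at least one and at most $b-1$ arguments, and vectors from $X$ in the others.

Choose a monomial in $X$ whose coefficient in $Q_{j+1}(T_X)$ has valuation $o_{j+1}$, and extract its coefficient from this congruence. The monomial involves at most $4bN$ coordinate directions. So $S$ contributes $\sum g_ih_i$, where each $g_i$ is a partial evaluation of $T$ at $u$ and at the corresponding standard basis vectors. There are at most $(4bN+1)^b$ such forms. Dividing by the chosen coefficient gives the result.
\end{proof}

\section{Collapses and Smooth Zeros}\label{sec:collapse}

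From now on each variable $z_i$ has a degree in $[d]$. A \emph{form} is a polynomial that is homogeneous for this grading, with a specified degree in $[d]$. We write $F_{[e]}$ for the component of degree $e$ of a power series $F$. When all variables are counted with weight one, we speak of \emph{ordinary} degree. A \emph{system} $\Phi=(\Phi_l)$ is a finite list of forms in $\ZZ_p[z]$, and $\Phi^{(e)}$ lists those of degree $e$. For $0\le j\le J$, \emph{layer} $j$ consists of the forms with $2^j\le\deg\Phi_l<2^{j+1}$.

\begin{definition}[Collapse]\label{def:collapse}
Let $2^j\le e<2^{j+1}$. A \emph{$\rho$-collapse} of $\Phi$ in layer $j$ and degree $e$ is an identity, homogeneous of degree $e$, of the form
\begin{equation}\label{eq:collapse}
a\cdot\Phi^{(e)}=\sum_{\deg\Phi_l<e}H_l\Phi_l+p^{-w}\sum_{i}g_ih_i+pF.
\end{equation}
Here $a$ is primitive, $0\le w<\rho$, $H_l\in\QQ_p[z]$, and $g_i,h_i,F\in\ZZ_p[z]$ are forms. We require that the products $g_ih_i$ consist of
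\begin{itemize}
\item at most $\rho$ products with $\deg g_i\le e/2$, and
\item for each $\Phi_l$ in a layer below $j$, at most $\rho$ products with $\deg g_i<\deg\Phi_l$.
\end{itemize}
\end{definition}

The products of the second kind will come from derivatives of the lower equations. Allowing them spares us from proving a Nullstellensatz for the lower layers.

A map is \emph{$\kappa$-smooth} at a point if its Jacobian there has a right inverse with entries in $p^{-\kappa}\ZZ_p$. Equivalently, no primitive combination of the rows of the Jacobian vanishes modulo $p^{\kappa+1}$. For a system, this depends only on the point modulo $p^{\kappa+1}$.

\begin{fact}[Hensel's lemma]\label{fact:hensel}
If $\Phi$ is $\kappa$-smooth at $z_0$ and $\Phi(z_0)\equiv0\pmod{p^L}$ with $L>2\kappa$, then $\Phi$ has a $\kappa$-smooth zero congruent to $z_0$ modulo $p^{L-\kappa}$.
\end{fact}

We also need the implicit function theorem with control of denominators.

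\begin{lemma}\label{lemma:chart}
Let $z_0$ be a $\kappa$-smooth zero of a system $\Phi$ of $M$ forms. We can split the coordinates as $y=(y',y'')$, with $M$ coordinates in $y''$, and find $W\in\ZZ_p[[u]]^M$ with $W(0)=0$ such that
\[
\psi(u)=z_0+p^{2\kappa}(u,W(u))
\]
satisfies $\Phi(\psi(u))=0$. Moreover, for every $F\in\ZZ_p[z]$ there are power series $H_l\in p^{-3\kappa}\ZZ_p[[p^{-2\kappa}y]]$ with
\begin{equation}\label{eq:chart}
F(z_0+y)=F\big(\psi(p^{-2\kappa}y')\big)+\sum_lH_l(y)\Phi_l(z_0+y).
\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be an $M\times M$ submatrix of the Jacobian whose determinant has least valuation, and let $y''$ correspond to its columns. By Cramer's rule, $B^{-1}$ times the Jacobian is integral. Multiplying by the right inverse shows that $p^\kappa B^{-1}$ is integral. Hence
\[
G(u,u')=p^{-2\kappa}B^{-1}\Phi\big(z_0+p^{2\kappa}(u,u')\big)
\]
has coefficients in $\ZZ_p$, and its linear part is $u'$ plus a linear function of $u$. So $(u,u')\mapsto(u,G)$ defines an automorphism of $\ZZ_p[[u,u']]$, and the ideal $(G)$ equals $(u'-W(u))$ for some $W$ with $W(0)=0$. This ideal contains $F(z_0+p^{2\kappa}(u,u'))-F(\psi(u))$, which gives~\eqref{eq:chart}.
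\end{proof}

The next two sections prove the following theorem.

\begin{theorem}\label{theo:smooth}
Let $\mu_0\ge\dots\ge\mu_J\ge2^{10d}$ be integers, put $\rho_j=\mu_j^{20d^2}$, and assume that $\mu_{j-1}\ge\rho_j$ for $1\le j\le J$. Let $\Phi$ be a system that, for every $j$, has at most $\mu_j$ forms in layers $j,\dots,J$ and has no $\rho_j$-collapse in layer $j$. If $p^K\le\mu_J$ or $p\ge\rho_0$, then $\Phi$ has a $K$-smooth zero over $\ZZ_p$.
\end{theorem}

\section{Small Primes}\label{sec:small}

We use a counting form of Chevalley's theorem for prime powers, in the spirit of Schanuel~\cite{Schanuel}.

\begin{fact}\label{fact:schanuel}
Let $G_1,\dots,G_M$ be polynomials over $\ZZ_p$ of ordinary degree at most $\delta$ that vanish at $0$ modulo $p^L$, where $M,\delta\ge1$. Their common zeros modulo $p^L$ have density at least $2^{-M\delta p^L}$.
\end{fact}

\begin{proof}
By Lucas's theorem, the indicator of the common zeros is the reduction modulo $p$ of the $\ZZ_p$-valued polynomial
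\[
\prod_{i\le M}\prod_{l<L}\Big(1-\binom{G_i}{p^l}^{p-1}\Big),
\]
whose degree is less than $m=M\delta p^L$. Its alternating sum over the points $\sum_{i\in S}u_i$, $S\subseteq[m]$, is zero for any vectors $u_1,\dots,u_m$. Since $0$ is a common zero, so is the sum over some nonempty $S$. Take the $u_i$ at random and apply a union bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:smooth} when $p^K\le\mu_J$]
We prove the following for $j=0,\dots,J+1$: there is a $\kappa_j$-smooth zero $z_0$ of the layers below $j$ at which all of $\Phi$ vanishes modulo $p^{K-2\kappa_j}$. For $j=0$ take $z_0=0$. The case $j=J+1$ is the theorem.

Assume the statement for some $j\le J$. Let $\Psi$ be layer $j$, and put
\[
\mu=\mu_j,\qquad\kappa=\kappa_j,\qquad\sigma=30d\kappa,\qquad t=(d+1)\sigma\le45d^2\kappa.
\]
Let $\psi$ be given by Lemma~\ref{lemma:chart} for the layers below $j$. For an integral vector $u$, the point $z(u)=\psi(p^\sigma u)$ is a $\kappa$-smooth zero of those layers. Modulo $p^K$, each $\Phi_l(z(u))$ is a polynomial in $u$ of ordinary degree at most $K$. Let $Z$ be the set of $u$ with $\Phi(z(u))\equiv0\pmod{p^{K-2\kappa}}$. Only the layers $j,\dots,J$ impose conditions, so $Z$ has density at least $2^{-\mu^3}$ by Fact~\ref{fact:schanuel}.

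Suppose that $u\mapsto\Psi(z(u))$ is $(t-1)$-smooth at some $u\in Z$. The columns of $\partial z/\partial u$ are integral and lie in the kernel of the Jacobian of the lower layers. Therefore layers $0,\dots,j$ together are $(\kappa+t)$-smooth at $z(u)$. Since $\kappa+t\le\kappa_{j+1}$, Fact~\ref{fact:hensel} gives the statement for $j+1$.

Suppose instead that there is no such $u$. We will construct a collapse. There are at most $p^{t\mu}\le p^{\mu^2}$ combinations of $\Psi$ modulo $p^t$. So there is a primitive $a$ such that the gradient of $a\cdot\Psi(z(u))$ vanishes modulo $p^t$ on a set $Z'$ of density at least $p^{-2\mu^3}$. Write $a\cdot\Psi(\psi(u))=\sum_bG_b(u)$, with $G_b\in\ZZ_p[u]$ homogeneous of ordinary degree $b$. For $1\le b\le d$ we then have
\begin{equation}\label{eq:gradient}
\sum_{b'\le b}p^{\sigma b'}\nabla G_{b'}(u)\equiv0\pmod{p^{\sigma(b+1)}}\qquad(u\in Z').
\end{equation}
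For $b=1$ this says that $G_1\equiv0\pmod{p^\sigma}$.

For $b\ge2$, let $T_b$ be the symmetric $b$-linear form with $T_b(u,\dots,u)=b!\,G_b(u)$. By Cauchy--Schwarz, a random parallelepiped with directions $s_1,\dots,s_{b-1}$ has all its vertices in $Z'$ with probability at least $p^{-2^b\mu^3}\ge p^{-\mu^4}$. For such a parallelepiped, the alternating sum of~\eqref{eq:gradient} over the vertices gives $T_b(s_1,\dots,s_{b-1},\cdot)\equiv0\pmod{p^\sigma}$. Thus $\bias_\sigma(T_b)\ge p^{-\mu^4}$.

Apply Proposition~\ref{prop:inverse} with $k=\sigma$, $c=\mu^4$ and $\ell=3d\kappa$. Here $D\le\mu^5$ and $N\le\mu^{5d}$, and $\ell>\ord(b!)+2\kappa b$. With $w=\mu^{7d}$ we obtain, for every $1\le b\le d$,
\begin{equation}\label{eq:local-rank}
G_b(p^{-2\kappa}y')\in p^{-w}\sum_{i\le\mu^{6d^2}}g_{b,i}(y')h_{b,i}(y')+p\ZZ_p[y'],
\end{equation}
where $g_{b,i},h_{b,i}$ are integral polynomials without constant terms.

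Let $e$ be the largest degree for which the corresponding part $a^{(e)}$ of $a$ is primitive. Take components of weighted degree $e$ in~\eqref{eq:chart}, with $F=a\cdot\Psi$. There are three contributions.
\begin{itemize}
\item The left side gives $a^{(e)}\cdot\Phi^{(e)}(y)$ plus an element of $p\ZZ_p[y]$. Indeed, forms of smaller degree contribute nothing, and those of larger degree have coefficients in $a$ divisible by $p$.
\item The first term on the right involves only $G_1,\dots,G_e$. By~\eqref{eq:local-rank} it gives, modulo $p\ZZ_p[y]$, $p^{-w}$ times a sum of at most $d^2\mu^{6d^2}$ products of two integral forms. Each product has a factor of degree at most $e/2$.
\item The term $H_l(y)\Phi_l(z_0+y)$ gives a multiple of $\Phi_l(y)$, and the products $\Phi_l(z_0+y)_{[e']}(H_l)_{[e-e']}$ for $1\le e'<\deg\Phi_l$. There is no term with $e'=0$, because $\Phi_l(z_0)=0$. The denominators divide $p^{3\kappa+2d\kappa}$, and hence $p^w$.
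\end{itemize}
This is a $\rho_j$-collapse in layer $j$, contrary to the hypothesis.
\end{proof}

\section{Large Primes}\label{sec:large}

Fact~\ref{fact:schanuel} is too expensive when $p$ is large. In this section we assume $p\ge\rho_0$ and work over $\FF=\FF_p$. We fix a nontrivial additive character $\chi$ of $\FF$.

\subsection{Counting over test algebras}

A \emph{test algebra} is a finite-dimensional commutative graded $\FF$-algebra $A$ with $A_0=\FF$ that is generated by $A_1$. An \emph{$A$-point} is a tuple $z$ with $z_i\in A_{\deg z_i}$. Let $Y_j(A)$ be the set of $A$-points at which the layers below $j$ vanish. Its expected size is
\[
X_j(A)=p^{\sum_i\dim A_{\deg z_i}-\sum_l\dim A_{\deg\Phi_l}},
\]
where $l$ runs over those layers. Put $\Delta_j=\rho_j$ for $j\le J$, and $\Delta_{J+1}=\mu_J$.

\begin{proposition}\label{prop:count}
Under the hypotheses of Theorem~\ref{theo:smooth}, if $p\ge\rho_0$, $0\le j\le J+1$ and $\dim A\le\Delta_j$, then
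\[
\big||Y_j(A)|/X_j(A)-1\big|\le p^{-\Delta_j}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theo:smooth} when $p\ge\rho_0$]
Let $A$ and $B$ be the truncations of $\FF[t,s]/(s^2)$ and $\FF[t]$ to degrees at most $d$. Then $Y_{J+1}(B)$ is the set of zeros of $\Phi$ over $\FF$. The fibers of $Y_{J+1}(A)\to Y_{J+1}(B)$ are the kernels of the Jacobian. By Proposition~\ref{prop:count}, their average size is less than $p$ times the size of the kernel of a matrix with independent rows. So the Jacobian has independent rows at some zero, and Fact~\ref{fact:hensel} lifts that zero.
\end{proof}

We prove Proposition~\ref{prop:count} by induction on $j$. For $j=0$ it is trivial. For $j=1$ the count is exact, since the absence of a collapse makes the linear forms independent modulo $p$. For the rest of the section, assume the proposition for some $1\le j\le J$. Let $\Psi$ be layer $j$, and write
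\[
Y=Y_j,\qquad X=X_j,\qquad\mu=\mu_j,\qquad\eta=p^{-\rho_j},\qquad\gamma=\mu^3.
\]
All test algebras used below, including fiber products, have dimension at most $\mu^{5d}\le\rho_j$. So the induction hypothesis applies to them.

Call $A\to B$ a \emph{linear quotient} if it is surjective and its kernel is generated in degree one. In that case $A'=A\times_BA$ is again a test algebra, and
\[
Y(A')=Y(A)\times_{Y(B)}Y(A),\qquad X(A')X(B)=X(A)^2.
\]
Let $q(z)$ be the size of the fiber of $Y(A)$ over $z\in Y(B)$, divided by $X(A)/X(B)$. The counts for $A$, $B$ and $A'$ give $\Ex q=1+O(\eta)$ and $\Ex q^2=1+O(\eta)$. We record the consequence.

\begin{fact}\label{fact:fibers}
For a linear quotient $A\to B$ as above, $\Ex_{z\in Y(B)}(q(z)-1)^2=O(\eta)$. In particular, the image of a uniform element of $Y(A)$ is within $O(\sqrt\eta)$ of uniform on $Y(B)$ in total variation.
\end{fact}

Fix a degree $e$ in layer $j$, so that $e\ge2$. Define
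\[
\E_D=\bigotimes_{g=1}^e\FF[t_{g,1},\dots,t_{g,D}]/(t_{g,1},\dots,t_{g,D})^2.
\]
Its component of degree $e$ is $(\FF^D)^{\otimes e}$. In particular, for $\E_1=\FF[t_1,\dots,t_e]/(t_1^2,\dots,t_e^2)$ we identify this component with $\FF$. The key step is the following relative form of the statement that bias implies low rank.

\begin{lemma}\label{lemma:relative}
For every nonzero vector $c$ over $\FF$,
\[
\big|\Ex_{z\in Y(\E_1)}\chi\big(c\cdot\Phi^{(e)}(z)\big)\big|<p^{-\gamma}.
\]
\end{lemma}

\subsection{Relative bias gives a collapse}

\begin{proof}[Proof of Lemma~\ref{lemma:relative}]
Let $\beta_0$ be the expectation in question, and suppose that $|\beta_0|\ge p^{-\gamma}$. Put $D=100e^2(e+\gamma+1)<\mu^4$ and $N=D^e$. For $z\in Y(\E_D)$, consider the tensor $T_z=c\cdot\Phi^{(e)}(z)\in(\FF^D)^{\otimes e}$, and let $\beta(z)$ be its bias.

\smallskip\noindent\emph{Step 1: $T_z$ is biased for most $z$.}
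Nonzero vectors $s_1,\dots,s_e\in\FF^D$ define a linear quotient $\E_D\to\E_1$ by $t_{g,i}\mapsto s_{g,i}t_g$. It sends $T_z$ to $T_z(s_1,\dots,s_e)$. By Fact~\ref{fact:fibers},
\[
\Ex\beta(z)=\beta_0+O(dp^{-D}+\sqrt\eta).
\]

We show that $\beta$ is concentrated. Let $B$ be the quotient of $\E_D$ by its $g$-th group of variables. A point over $\bar z\in Y(B)$ has the form $\bar z+\sum_it_{g,i}\xi_i$. Here $\xi_1,\dots,\xi_D$ range independently over one vector space, the kernel of the linearized equations at $\bar z$. On this fiber, $\beta$ is the average over $s\in\FF^D$ of a function of $\sum_is_i\xi_i$ that is bounded by $1$. For linearly independent $s,s'$, these two sums are independent and uniform. So $\beta$ has variance $O(p^{1-D})$ on each fiber, and
\begin{equation}\label{eq:one-slot}
\Ex_{(z,z')\in Y(\E_D\times_B\E_D)}|\beta(z)-\beta(z')|=O\big(p^{(1-D)/2}\big).
\end{equation}

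Now take $3e$ groups of $D$ variables. Let $A^*$ be the monomial test algebra whose nonzero monomials use at most one variable from each group, to the first power, and lie within a window of $e$ consecutive groups. Each of the $2e+1$ windows gives a linear quotient isomorphic to $\E_D$. Two successive windows give a linear quotient of the form $\E_D\times_B\E_D$. The first and last windows give the linear quotient $\E_D\times_\FF\E_D$, whose set of points is $Y(\E_D)^2$. Choose a uniform point of $Y(A^*)$ and compare the values of $\beta$ on successive windows. By~\eqref{eq:one-slot} and Fact~\ref{fact:fibers}, independent uniform $z,z'\in Y(\E_D)$ satisfy
\[
\Ex|\beta(z)-\beta(z')|=O\big(dp^{(1-D)/2}+d\sqrt\eta\big).
\]
All these errors are less than $p^{-2\gamma}$. So $\beta(z)\ge p^{-\gamma-1}$ for at least half of the points $z\in Y(\E_D)$. By Lemma~\ref{lemma:equation} with $k=1$, there is a nonzero polynomial $Q$ over $\FF$, of degree at most $4N$, with $Q(T_z)=0$ at these points.

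\smallskip\noindent\emph{Step 2: the equation holds identically.}
The coordinates of an $\E_D$-point, and the scalar equations defining $Y(\E_D)$, are indexed by variables or forms together with monomials of $\E_D$. Say that one belongs to \emph{stage} $g$ if the last group occurring in its monomial is $g$. The equations of stage $g$ are homogeneous linear in the coordinates of stage $g$. Their coefficients are polynomials of ordinary degree at most $d$ in the earlier coordinates.

Apply Fact~\ref{fact:fibers} to the quotients of $\E_D$ obtained by removing the last groups. A fiber on which the linear equations are dependent has $q\ge p$. Hence some point of $Y(\E_D)$ has independent equations at every stage. Fix, at each stage, a maximal minor that is nonzero at this point, and solve for the corresponding coordinates by Cramer's rule. This gives a rational parametrization $\varphi$ by the remaining $\nu$ coordinates, where $p^\nu=X(\E_D)$.

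There are at most $M=\mu_0^{5d}$ equations, so each stage multiplies degrees by at most $3dM$. We can therefore write $\varphi$ with a common denominator $\delta$, whose nonvanishing ensures that all the chosen minors are nonzero, and with all degrees at most $(3dM)^d\le\mu_0^{6d^2}$. The map $\varphi$ is injective on $\{\delta\ne0\}$. By the Schwartz--Zippel lemma and the count for $\E_D$, its image contains more than nine tenths of $Y(\E_D)$.

After clearing denominators, $Q(T_\varphi)$ has degree at most $\mu_0^{11d^2}$ and vanishes on at least a third of $\FF^\nu$. Since $p\ge\mu_0^{20d^2}$, it is identically zero.

Replace $Q$ by a nonzero polynomial of least degree with $Q(T_\varphi)=0$. It is nonconstant and has degree less than $p$. So $\partial_IQ(T_\varphi)\ne0$ for some $I=(i_1,\dots,i_e)$. By Schwartz--Zippel again, there is a point $z_0$ in the image of $\varphi$ with $\partial_IQ(T_{z_0})\ne0$.

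\smallskip\noindent\emph{Step 3: extracting a collapse.}
At $z_0$, the Jacobian of the scalar equations with respect to the solved coordinates is block triangular and invertible. So $\varphi$ parametrizes the formal neighborhood of $z_0$ in the scheme that they define. It follows that $Q(T_{z_0+\xi})$ lies in the ideal of $\FF[[\xi]]$ generated by the coordinates of $\Phi_l(z_0+\xi)$, for $\Phi_l$ in the layers below $j$.

Put $\lambda=t_{1,i_1}+\dots+t_{e,i_e}$. Substitute $\xi_i=y_i\lambda^{\deg z_i}$, where $y_i$ is a scalar variable of the same degree as $z_i$. Then $\Phi_l(z_0+\xi)$ becomes a polynomial in $y$ with top component $\Phi_l(y)\lambda^{\deg\Phi_l}$. For the lower layers it has no constant term. The top component of $T_{z_0+\xi}$ is $e!\,c\cdot\Phi^{(e)}(y)$ in the entry $I$, and zero in the other entries.

Take components of degree $e$ in the ideal membership above. The polynomial $Q(T_{z_0+\xi})$ contributes
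\[
e!\,\partial_IQ(T_{z_0})\;c\cdot\Phi^{(e)}(y),
\]
together with products of at least two components of entries of $T_{z_0+\xi}$, each of positive degree. Every such product is divisible by one of at most $dN$ forms of degree at most $e/2$. The generators coming from $\Phi_l$ contribute a multiple of $\Phi_l(y)$, and multiples of at most $d\dim\E_D$ forms of smaller degree. Lifting to $\ZZ_p$ gives a $\rho_j$-collapse in layer $j$ with $w=0$, a contradiction.
\end{proof}

\subsection{Completing the count}

\begin{proof}[Proof of Proposition~\ref{prop:count} for $j+1$]
Let $\dim A\le\Delta_{j+1}$, and note that $\Delta_{j+1}\le\mu$. For a function $\phi$ on $Y(A)$, write $S_A(\phi)=X(A)^{-1}\sum_{z\in Y(A)}\phi(z)$. By orthogonality,
\begin{equation}\label{eq:fourier}
\frac{|Y_{j+1}(A)|}{X_{j+1}(A)}=\sum_aS_A(\phi_a),\qquad\phi_a(z)=\chi\Big(\sum_la_l(\Psi_l(z))\Big),
\end{equation}
where each $a_l$ runs over the linear functionals on $A_{\deg\Psi_l}$. There are at most $p^{\mu^2}$ terms. The term $a=0$ is within $\eta$ of $1$.

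Fix $a\ne0$, and let $e$ be the largest degree in which some $a_l$ is nonzero. Since $A_1$ generates $A$, there are $\tau_1,\dots,\tau_e\in A_1$ such that $c=(a_l(\tau_1\cdots\tau_e))_{\deg\Psi_l=e}$ is nonzero. Starting from $A^{(0)}=A$ and $\phi^{(0)}=\phi_a$, define
\[
A^{(g)}=A^{(g-1)}\times_{A^{(g-1)}/(\tau_g)}A^{(g-1)},\qquad
\phi^{(g)}(z,z')=\overline{\phi^{(g-1)}(z)}\,\phi^{(g-1)}(z'),
\]
where $A$ is embedded diagonally at each step. Cauchy--Schwarz over $Y(A^{(g-1)}/(\tau_g))$, whose size is at most twice the expected size, gives
\begin{equation}\label{eq:CS}
\big|\tfrac12S_{A^{(g-1)}}(\phi^{(g-1)})\big|^2\le\tfrac12S_{A^{(g)}}(\phi^{(g)}).
\end{equation}

The algebra $A^{(e)}$ is the subalgebra of $A^{\{0,1\}^e}$ generated by the diagonal copy of $A$ and by the elements $t_g=(\omega_g\tau_g)_\omega$. The function $\phi^{(e)}$ is defined like $\phi_a$, using the functionals
\[
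a_l'(\xi)=\sum_{\omega\in\{0,1\}^e}(-1)^{e-|\omega|}a_l(\xi_\omega).
\]
These vanish on any product of an element of $A$ with a monomial in $t_1,\dots,t_e$ that misses some $t_g$. Hence $a'_l=0$ if $\deg\Psi_l<e$. If $\deg\Psi_l=e$, then $a_l'$ factors through $A^{(e)}/(A_1)$ and takes the value $c_l$ on $t_1\cdots t_e$.

As $t_g^2=\tau_gt_g$, the algebra $A^{(e)}/(A_1)$ is a quotient of $\E_1$. The element $t_1\cdots t_e$ is nonzero in it, and every nonzero ideal of $\E_1$ contains this element. So $A^{(e)}/(A_1)=\E_1$, and $\phi^{(e)}$ is the pullback of $\chi(c\cdot\Phi^{(e)})$ under this linear quotient. Fact~\ref{fact:fibers}, Lemma~\ref{lemma:relative} and~\eqref{eq:CS} now give
\[
|S_A(\phi_a)|\le2\big(2p^{-\gamma}\big)^{2^{-d}}\le p^{-3\mu^2}.
\]
The total error in~\eqref{eq:fourier} is at most $\eta+p^{-2\mu^2}\le p^{-\Delta_{j+1}}$, as required.
\end{proof}

\section{Minimal Models}\label{sec:models}

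Let $f_1,\dots,f_r\in\ZZ_p[x_1,\dots,x_n]$ be forms of degree at most $d$, where each $x_i$ has degree one. Fix $k\ge d$.

\begin{definition}[Model]\label{def:model}
A \emph{model} of $f$ of level $k$ consists of auxiliary variables $y$, with degrees in $[d]$, and a system $\Phi$ in $\ZZ_p[x,y]$ with the following properties.
\begin{enumerate}
\item For each $e$, there are equally many auxiliary variables and forms of degree $e$, say $m_e$. The $m_e\times m_e$ matrix $L_e$ of coefficients of these variables in these forms is nonsingular.
\item Each $f_i$ lies in $p^k\ZZ_p[x,y]+(\Phi)\,\QQ_p[x,y]$.
\end{enumerate}
Given prices $0<\alpha_1\le\dots\le\alpha_d=1$, the \emph{cost} of the model is $\sum_e\alpha_e\ord\det L_e$.
\end{definition}

The forms $f_i-p^ky_i$ give a model of cost at most $kr$. Costs lie in a discrete subset of $[0,\infty)$, so there is a model of least cost. We call a model \emph{minimal} if it has least cost and, subject to this, the fewest variables.

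\begin{lemma}\label{lemma:few}
A minimal model satisfies $\sum_e\alpha_em_e\le(d+1)^dr$.
\end{lemma}

\begin{proof}
If some $L_e$ had a unit entry, we could use the corresponding form to eliminate the corresponding variable. This replaces $L_e$ by a Schur complement and preserves the cost. So every $L_e$ is divisible by $p$.

Fix $e$, and substitute $y_i/p$ for every auxiliary variable $y_i$ of degree $e$. Forms of smaller degree do not change. Forms of degree $e$ remain integral, and $\ord\det L_e$ drops by $m_e$. We multiply the forms of larger degree by $p^d$, which makes them integral. Each $f_i$ is now congruent modulo the new ideal to $p^{k-d}F_i$, for an integral form $F_i$ of the same degree. Adjoin new variables $y_i'$ and the forms $F_i-p^dy_i'$. The result is again a model of level $k$. Minimality of the cost gives
\[
\alpha_em_e\le d\Big(r+\sum_{e'>e}\alpha_{e'}m_{e'}\Big).
\]
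So the quantity $r+\sum_{e'\ge e}\alpha_{e'}m_{e'}$ grows by a factor of at most $d+1$ when $e$ decreases by one.
\end{proof}

\begin{lemma}\label{lemma:trade}
If a minimal model satisfies an identity~\eqref{eq:collapse} in degree $e$, then
\[
(w+1)\sum_i\alpha_{\deg g_i}\ge\alpha_e.
\]
\end{lemma}

\begin{proof}
After a unimodular change of the forms of degree $e$, we may assume that $a\cdot\Phi^{(e)}$ is one of them. For each $i$, adjoin a variable $y_i'$ of degree $\deg g_i$ and the form $g_i-p^{w+1}y_i'$. Then replace $a\cdot\Phi^{(e)}$ by $F+\sum_iy_i'h_i$. By~\eqref{eq:collapse}, the new ideal over $\QQ_p$ contains the old one, so condition (2) persists.

The matrices in degrees below $e$ become block triangular, and their contribution to the cost rises by $(w+1)\sum_i\alpha_{\deg g_i}$. The terms $H_l\Phi_l$, $g_ih_i$ and $y_i'h_i$ are products of forms of positive degree, so they have no linear part. Hence one row of $L_e$ is divided by $p$, which saves $\alpha_e$. The total cost cannot decrease.
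\end{proof}

\begin{lemma}\label{lemma:measure}
If a model of level $k$ has a $K$-smooth zero over $\ZZ_p$, then
\[
\Pr_{x\in\ZZ_p^n}\big[f(x)\equiv0\bmod p^k\big]\ge p^{-(2K+1)n-\sum_e\ord\det L_e}.
\]
\end{lemma}

\begin{proof}
Let $M=\sum_em_e$. Let $U_t$ be the set of $(x,y)\in\ZZ_p^{n+M}$ with $\Phi(x,y)\equiv0\pmod{p^t}$, where $t$ is large. Take $\psi$ from Lemma~\ref{lemma:chart}. The set $U_t$ contains every point obtained from some $\psi(u)$, $u\in p\ZZ_p^n$, by changing the $M$ solved coordinates by multiples of $p^t$. So its measure is at least $p^{-(2K+1)n-tM}$.

On the other hand, condition (2) shows that $f(x)\equiv0\pmod{p^k}$ on $U_t$ once $t$ is large enough. Fix $x$ and integrate over the auxiliary variables one degree at a time. The fiber of $U_t$ over $x$ has measure at most $p^{\sum_e\ord\det L_e-tM}$. Comparing the two estimates proves the lemma.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:final}

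\subsection{Main proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $f_1,\dots,f_r$ be an anisotropic system in $n$ variables over $\QQ_p$. We may assume that its coefficients lie in $\ZZ_p$. Put
\[
E=(31d^3)^J,\qquad\mu_*=2^{10d^2}r,\qquad p_*=\mu_*^{20d^2E}.
\]
Set $\mu_J=\mu_*$ if $p\ge p_*$, and $\mu_J=p_*^K$ otherwise. In both cases $\mu_J\ge(d+1)^dr$ and $\mu_J\ge2^{10d}$.

We now choose the prices. Let $\alpha_e=1$ for $2^J\le e\le d$. For $j=J,\dots,1$ in turn, with $\rho_j=\mu_j^{20d^2}$, define
\[
\alpha_{e-1}=\alpha_e/\rho_j^3\quad(2^{j-1}<e\le2^j),\qquad\mu_{j-1}=\mu_J/\alpha_{2^{j-1}}.
\]
Then $\mu_{j-1}=\mu_j\rho_j^{3\cdot2^{j-1}}$, so $\rho_j\le\mu_{j-1}\le\mu_j^{31d^3}$. It follows that $\mu_0\le\mu_J^E$. Thus $p\ge\rho_0=\mu_0^{20d^2}$ in the first case, and $p^K\le\mu_J$ in the second.

Let $k\ge d$, and let $\Phi$ be a minimal model of level $k$. By Lemma~\ref{lemma:few},
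\[
\sum_l\alpha_{\deg\Phi_l}\le\mu_J=\mu_j\alpha_{2^j}\qquad(0\le j\le J).
\]
So there are at most $\mu_j$ forms in layers $j,\dots,J$.

Suppose that $\Phi$ has a $\rho_j$-collapse in layer $j$ and degree $e$. We have $\alpha_{e'-1}\le\alpha_{e'}/\rho_j^3$ for all $2\le e'\le2^j$. A product of the first kind in Definition~\ref{def:collapse} has $\deg g_i\le e/2<2^j$, so $\alpha_{\deg g_i}\le\alpha_{2^j}/\rho_j^3$. A product of the second kind attached to $\Phi_l$ has $\alpha_{\deg g_i}\le\alpha_{\deg\Phi_l}/\rho_j^3$. Therefore
\[
(w+1)\sum_i\alpha_{\deg g_i}\le\frac{\rho_j^2}{\rho_j^3}\Big(\alpha_{2^j}+\sum_l\alpha_{\deg\Phi_l}\Big)\le\frac{1+\mu_j}{\rho_j}\,\alpha_{2^j}<\alpha_e.
\]
This contradicts Lemma~\ref{lemma:trade}. All hypotheses of Theorem~\ref{theo:smooth} hold, so $\Phi$ has a $K$-smooth zero.

The cost of $\Phi$ is at most $kr$, so $\sum_e\ord\det L_e\le kr/\alpha_1\le k\mu_0$. By Lemma~\ref{lemma:measure},
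\begin{equation}\label{eq:density}
\Pr\big[f(x)\equiv0\bmod p^k\big]\ge p^{-(2K+1)n-k\mu_0}.
\end{equation}

Since $f$ is anisotropic, compactness gives a $k_0$ such that $f$ has no primitive zero modulo $p^{k_0}$. By homogeneity, every zero $x$ modulo $p^k$ then has $\ord x\ge(k-k_0)/d$. So the left side of~\eqref{eq:density} is at most $p^{-n(k-k_0)/d}$. Letting $k\to\infty$, we conclude that
\[
n\le d\mu_0\le d\,p_*^{KE}.
\]
As $K$ and $E$ are $d^{O(\log d)}$, the right side is at most $(2r)^{d^{O(\log d)}}$.
\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{coro:rational}]
Birch's theorem~\cite{Birch} states that a nonsingular form of degree $d$ over $\QQ$ in more than $(d-1)2^d$ variables has a nontrivial rational zero if it has nontrivial zeros over $\mathbb{R}$ and over every $\QQ_p$. Theorem~\ref{theo:main} supplies the $p$-adic zeros.
\end{proof}

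\begin{proof}[Proof of Corollary~\ref{coro:warning}]
By the Chinese remainder theorem we may take $m=p^k$. After a translation, the given zero is $0$. The $f_i$ have at most $rd$ homogeneous components of positive degree. Put $n_0=v(d,rd)+1$, and let $\Lambda\colon\ZZ_p^{n_0}\to\ZZ_p^n$ be a uniformly random linear map. There is always a primitive $s\in\ZZ_p^{n_0}$ such that all these components vanish at $\Lambda s$, and then $f(\Lambda s)\equiv0\pmod{p^k}$.

For each fixed primitive $s$, the vector $\Lambda s$ is uniform. A union bound over the at most $p^{kn_0}$ classes of $s$ modulo $p^k$ shows that the zeros of $f$ modulo $m$ have density at least $m^{-n_0}$. Theorem~\ref{theo:main} gives $n_0\le(2r)^{d^{O(\log d)}}$.
\end{proof}

\end{document}
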